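\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\ve}{\varepsilon}
\newcommand{\ls}{\lesssim}
\newcommand{\tm}{\tilde\mu}
\newcommand{\cS}{\mathcal S}
\newcommand{\cE}{\mathcal E}
\newcommand{\cU}{\mathcal U}
\newcommand{\vt}{\vartheta}
\begin{document}

\title{The singular limit of saturated chemotaxis models for all time: point dynamics through blow-up and collisions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the two-dimensional parabolic-elliptic Patlak--Keller--Segel system with a bounded or a volume-filling mobility, and let the saturation density tend to infinity. For any mass, and with no symmetry or preparation of the data, a subsequence converges for all time to a smooth density plus finitely many Dirac masses. An atom has mass at least $8\pi$ when it is created, is supercritical immediately afterwards, never loses mass, and merges permanently with any atom it meets. Outside a locally finite set of times, its velocity is $\Gamma(M)$ times the chemical gradient generated by the other cells, where $\Gamma(M)<1$ is determined by a stationary aggregate of the same mass $M$. This proves the law of motion predicted by Vel\'azquez and continues it through every blow-up and collision. The main tool is an approximate momentum balance, whose source term stays bounded although the dissipated energy diverges.
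\end{abstract}

\section{Introduction}
Cells that climb the gradient of a chemical of their own making are commonly modelled by the Patlak--Keller--Segel (PKS) system \cite{Pa,KS}:
\begin{equation}\label{pks}
\partial_t\rho=\Delta\rho-\nabla\cdot(\eta(\rho)\nabla\phi),\qquad \theta\partial_t\phi=\Delta\phi-\alpha\phi+\rho .
\end{equation}
Here $\rho$ is the cell density, $\phi$ the chemical concentration, $\eta$ the mobility, $\alpha>0$ a decay rate and $\theta\ge0$ a response time. In two dimensions the choice $\eta(\rho)=\rho$ allows Dirac masses to form in finite time \cite{JL,HV,SS}. Real populations form finite peaks, so one uses mobilities that saturate at a large density \cite{V1,HP}. Ding, Wang and Zhou \cite{DWZ} designed a positive, energy dissipative, second-order scheme for the classical and the saturated mobilities, and used it to simulate blow-up. Their error estimate depends on the smoothness of the exact solution. It leaves open what the saturated models describe once peaks have formed.

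For $\theta=0$, Vel\'azquez \cite{V1,V2} answered this question by matched asymptotics. Each peak should become a point mass that absorbs the surrounding cells and moves with a mobility $\Gamma(M)$ depending on its mass. Rigorous limits have been obtained for other regularizations. Dolbeault and Schmeiser \cite{DS}, following Poupaud \cite{Po}, mollified the interaction kernel and obtained measure solutions with a defect measure. Assuming smoothly moving atoms, they derived a point dynamics with $\Gamma\equiv1$. Luckhaus, Sugiyama and Vel\'azquez \cite{LSV} treated two further regularizations, proved that the limits consist of finitely many atoms and a regular part, and showed that they depend on the regularization. Limits of classical solutions are studied in \cite{CLW}, and precise descriptions up to the blow-up time are given in \cite{CGMN,BC}.

Two obstacles remain. First, the compactness theory of \cite{DS,LSV} rests on the symmetry of the nonlinear term \cite{SS}, and a saturated mobility in \eqref{pks} destroys this symmetry. Second, a description by smoothly moving atoms applies only between blow-ups and collisions, as is pointed out in \cite{Bl}. For smooth data it therefore has no starting point.

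In this work both obstacles are removed for $\theta=0$. We show that the saturated flows are compact for all time, that atoms form and persist, and that they obey Vel\'azquez's law of motion. Nothing is assumed about the way in which they are created or collide. Convergence is proved along subsequences; uniqueness of the limit is not proved here.

Let $\ve^{-2}$ be the saturation density and $L=\log(1/\ve)$. The total dissipation is only bounded by $CL$, which a priori allows speeds of order $\sqrt L$. We show that at almost all times every peak is within a power of $\ve$ of a stationary aggregate. A corrector then replaces the friction inside the peak by the constant $1/\Gamma(M)$. Finally, we extend this constant to a weight defined at all times by averaging over about $L$ length scales. The variation of the weight along the flow is bounded by the dissipation divided by $L$, even during blow-ups and collisions. This yields a momentum balance that replaces the lost symmetry. The static analysis borrows from the theory of the Liouville equation \cite{LS,CL}, and the overall strategy is in the spirit of the study of Ginzburg--Landau vortex collisions in \cite{BOS}.

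Section 2 introduces the models and Section 3 states the main theorem. The momentum balance is derived in Section 4, and the convergence analysis is carried out in Section 5. Section 6 concludes. Three static results are proved in the appendices.

\section{Chemotaxis models}
We work on $\T=(\R/4\mathbb Z)^2$. Other square tori reduce to this one by scaling, and the Neumann problem on a square does so by even reflection. Let $G$ be the Green function of $-\Delta+\alpha$. For $|x|\le2$,
\[
G(x)=-\tfrac1{2\pi}\log|x|+G_0(x),\qquad |\nabla G_0(x)|\le C|x|\log(4/|x|).
\]
We study
\begin{equation}\label{sys}
\partial_t\rho+\nabla\cdot J=0,\qquad J=-\nabla\rho+\eta_\ve(\rho)\nabla\phi,\qquad \phi=G*\rho,
\end{equation}
where $\eta_\ve(\rho)=\ve^{-2}\eta(\ve^2\rho)$ and $\eta$ is one of the saturated mobilities of \cite{DWZ}:
\begin{itemize}
\item[(B)] the bounded mobility $\eta(s)=s/(1+s)$, for which we set $a_*=\infty$;
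\item[(V)] the volume-filling mobility $\eta(s)=s(1-s)$, for which we set $a_*=1$.
\end{itemize}
The initial data are smooth and satisfy
\begin{equation}\label{data}
0<\rho_0^\ve\le\tfrac12\ve^{-2},\qquad \int\rho_0^\ve=m,\qquad \sup_\ve\int\log_-\rho^\ve_0<\infty,\qquad \rho_0^\ve\rightharpoonup\mu_0,
\end{equation}
where $\log_-s=\max\{-\log s,0\}$. Any fixed smooth positive function is admissible for small $\ve$, and $\mu_0$ may also contain atoms.

We fix a final time $T$. The constants $c,C>0$ and those implied by $\ls$ depend only on $\alpha,\eta,T$ and the bounds in \eqref{data}. Unless stated otherwise, $o(1)$ refers to $\ve\to0$. We write $\rho(E)=\int_E\rho$, and $\vt$ is a radial cutoff equal to $1$ on $B_1$ and supported in $B_2$.

Let $f_\ve(0)=0$, with $f_\ve'(\rho)=\log\rho+\ve^2\rho$ in case (B) and $f_\ve'(\rho)=\log\rho-\log(1-\ve^2\rho)$ in case (V). With $w=f_\ve'(\rho)-\phi$ we have $J=-\eta_\ve\nabla w$, and
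\[
\frac{d}{dt}\int\Big(f_\ve(\rho)-\frac12\rho\phi\Big)=-D,\qquad D(t)=\int\frac{|J|^2}{\eta_\ve(\rho)} .
\]

\begin{lemma}\label{apriori}
For small $\ve$ the solution is global, and there is $\bar a<a_*$ with $\ve^2\rho\le\bar a$. Hence $\rho\ls\eta_\ve(\rho)\le\rho$. Moreover,
\[
\ve^{2+k}|\nabla^k\rho|+\ve^k|\nabla^k\phi|\ls1\quad(k=1,2,\ t\ge\ve^2),\qquad \int_0^\infty D\ls L,\qquad \sup_{t\le T}\int\log_-\rho\ls1 .
\]
\end{lemma}
\begin{proof}
Use the variables $x/\ve$, $t/\ve^2$ and $u=\ve^2\rho$. Then $0\le\eta(u)\le1$ and $\|\nabla\phi\|_\infty\ls\|u\|_\infty^{1/2}$. Duhamel's formula over unit time intervals gives $\sup u\ls1+(\sup u)^{1/2}$. So $u$ is bounded, and interior regularity gives the derivative bounds. In case (V), $z=1-u$ solves $z_t=\Delta z+\nabla\cdot(zu\nabla\phi)$, which has a bounded drift. Also $z(0)\ge\frac12$ and $\int_{B_R}z\ge\pi R^2-m$. The Gaussian lower bound for the fundamental solution \cite{Ar} gives $z\ge c$.

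In the original variables $0\le\phi\ls L$, so the energy is $O(L)$ and $\int D\ls L$. Finally, let $\Phi(s)=(s-1-\log s)1_{s<1}$. Two integrations by parts and $\eta_\ve(s)\le s$ give
\[
\frac d{dt}\int\Phi(\rho)\le-\|\nabla\log_-\rho\|_2^2+\alpha\int\phi\log_-\rho .
\]
Since $\|\phi\|_2\ls1$, the Poincar\'e and Gronwall inequalities finish the proof.
\end{proof}

The pressure $P_\ve(\rho)=\int_0^\rho s\,\eta_\ve(s)^{-1}ds$ satisfies $\rho\le P_\ve\le\rho(1+C\ve^2\rho)$ and $\rho\nabla w=\nabla P_\ve-\rho\nabla\phi$. Thus, for every vector field $\xi$,
\begin{equation}\label{mom}
\int\frac{\rho}{\eta_\ve}J\cdot\xi=\int P_\ve\,\nabla\cdot\xi+\frac12\iint(\xi(x)-\xi(y))\cdot\nabla G(x-y)\rho(x)\rho(y).
\end{equation}
The left side is $O(D^{1/2}\|\xi\|_{L^2(\rho)})$. Take any point as origin, let $\xi\in C^1(\R^2;\R^2)$, and put $K_\xi(x,y)=(\xi(x)-\xi(y))\cdot(x-y)/|x-y|^2$. Applying \eqref{mom} to $\vt(2\,\cdot)\xi$ gives
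\begin{equation}\label{planar}
\Big|\int_{B_1}P_\ve\nabla\cdot\xi-\frac1{4\pi}\iint_{B_1\times B_1}K_\xi\,\rho\rho\Big|\ls(1+D)^{1/2}\|\xi\|_{L^2(B_1,\rho)}+\|\xi\|_{C^1(B_1\setminus B_{1/2})}.
\end{equation}

\section{The point dynamics}
\subsection{Stationary aggregates}
For $0\le a<a_*$ let $\eta^a(s)=\eta(as)/a$, with $\eta^0(s)=s$, and let $P^a(s)=\int_0^s r\,\eta^a(r)^{-1}dr$. Let $g_a$ solve $g_a'=\eta^a(g_a)$, $g_a(0)=1$. Let $V_a$ be the radial solution of $-\Delta V_a=g_a(V_a)$ in $\R^2$ with $V_a(0)=0$. Define $U_a=g_a(V_a)$, $M(a)=\int U_a$ and
\[
\Lambda(a)=\sup_{\psi\in C_c^\infty(\R^2)}\int\big(2U_a\,\partial_1\psi-\eta^a(U_a)|\nabla\psi|^2\big).
\]
Thus $\Lambda$ is the least dissipation needed to translate $U_a$ at unit speed. The next lemma is proved in Appendix A.

\begin{lemma}\label{profile}
The following hold locally uniformly in $a\in[0,a_*)$.
\begin{itemize}
\item[(a)] $(1+|y|)^{-C}\ls U_a\ls(1+|y|)^{-7/2}$, $|\partial_a\log U_a|\ls\log(2+|y|)$, and $8\pi\int P^a(U_a)=M(a)^2$.
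\item[(b)] $M$ is an increasing, locally bi-Lipschitz map of $[0,a_*)$ onto $[8\pi,\infty)$.
\item[(c)] Let $U\not\equiv0$ be a nonnegative, bounded, integrable $C^1$ solution of $\nabla U=-\eta^a(U)\big(\frac{y}{2\pi|y|^2}*U\big)$ with $a\sup U<a_*$. Then $U=bU_{ab}(\sqrt b(\cdot-y_0))$ for some $b>0$ and $y_0$.
\item[(d)] If $\Delta z+\eta^a(U_a)z=0$ in $\R^2$, $|z|\le1+|y|$, $z(0)=0$ and $\nabla z(0)=0$, then $z=0$.
\item[(e)] $\Lambda$ is Lipschitz, $\Lambda(0)=8\pi$, and $\Lambda(a)>M(a)$ for $a>0$. There are functions $\Psi^j=\Psi(|y|)y_j/|y|$, $j=1,2$, growing at most polynomially together with two derivatives, such that $Z^j=U_ae_j-\eta^a(U_a)\nabla\Psi^j$ is divergence free and
\[
\int U_a\nabla\Psi^j=\Lambda e_j,\qquad\int_{|y|>R}U_a\Big(|\nabla\Psi^j|^2+\frac{|\Psi^j|^2}{|y|^2}\Big)\ls(1+R)^{-c}.
\]
\end{itemize}
\end{lemma}

The mobility of a point mass is defined by
\[
\Gamma(M(a))=M(a)/\Lambda(a).
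\]
It is locally Lipschitz on $[8\pi,\infty)$, with $\Gamma(8\pi)=1$ and $0<\Gamma(M)<1$ for $M>8\pi$. For $M=M(a)>8\pi$, the aggregate of mass $M$ in the original variables is $\cU_M(x)=\lambda^{-2}U_a(x/\lambda)$, where $\lambda=\ve/\sqrt a$.

\subsection{The main result}
\begin{theorem}\label{main}
{\bf(Global point dynamics)} Assume \eqref{data}, in case {\rm(B)} or {\rm(V)}. Every sequence $\ve\to0$ has a subsequence along which $\rho(t)\rightharpoonup\mu_t$, locally uniformly in $t\ge0$. The curve $\mu_t$ is weakly continuous, and $\Sigma=\{(t,x):\mu_t(\{x\})\ge8\pi\}$ is closed. Moreover:
\begin{itemize}
\item[(i)] For every $t>0$, $\mu_t=\varrho(t)\,dx+\sum_jM_j\delta_{x_j}$ with finitely many atoms, all of mass $M_j\ge8\pi$. On $\{t>0\}\setminus\Sigma$ the convergence is locally smooth, and $\partial_t\varrho=\Delta\varrho-\nabla\cdot(\varrho\nabla G*\mu_t)$.
\item[(ii)] If $\psi(t,x)$ is smooth and $\nabla\psi=0$ near $\Sigma$, then for $t>0$
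\[
\frac d{dt}\int\psi\,d\mu_t=\int\partial_t\psi\,d\mu_t+\int\varrho\,\big(\Delta\psi+\nabla\psi\cdot\nabla G*\mu_t\big).
\]
\item[(iii)] Each $(t_0,x_0)\in\Sigma$ starts a unique continuous curve $(t,x(t))\in\Sigma$, $t_0\le t<\infty$. Its mass $M(t)=\mu_t(\{x(t)\})$ is nondecreasing, and $M(t)>8\pi$ for $t>t_0$. Curves that meet coincide afterwards, and at most $m/8\pi$ atoms are ever created.
\item[(iv)] Outside a locally finite set of times, each such curve is locally absolutely continuous and
\begin{equation}\label{law}
\dot x(t)=\Gamma(M(t))\,A(t),\qquad A(t)=\int_{y\ne x(t)}\nabla G(x(t)-y)\,d\mu_t(y).
\end{equation}
There the integral converges absolutely for a.e.\ $t$, and $A$ is locally integrable.
\end{itemize}
\end{theorem}

\begin{remark}
Statement (ii) says that an atom gains exactly the mass that flows into it. Where $\varrho$ is continuous up to the atom and $|x-x(t)||\nabla\varrho|\to0$, it reads $\dot M=M\varrho(t,x(t))$. Together with \eqref{law}, this is a system of the form found formally in \cite{V1}. Since $\Gamma<1$, it differs from the one in \cite{DS}. For the Neumann problem on a square, reflection gives the thresholds $4\pi$ on a side and $2\pi$ at a corner.
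\end{remark}

\section{Structure of the saturated flow}
\subsection{Cores}
We enlarge $\bar a<a_*$ so that $M(\bar a)\ge m+2$. The following description of the peaks is proved in Appendix B.

\begin{proposition}\label{cores}
There are $\sigma,c_0\in(0,\frac1{10})$ with the following property. Let $\ve$ be small, $t\ge\ve^2$ and $D(t)\le\ve^{-1}$, and set $R_D=c_0(1+D)^{-1/2}$. Then there is a finite, possibly empty, family of discs $B_i=B(X_i,\ve^{1-\sigma})$, called cores, and masses $M_i=M(a_i)$ with $L^{-2}\le a_i\le\bar a$, such that
\begin{itemize}
\item[(a)] $|\rho/\cU_{M_i}(\cdot-X_i)-1|\le\ve^\sigma$ in $B_i$;
\item[(b)] $\ve^2\rho\le L^{-2}$ outside the cores;
\item[(c)] $|X_i-X_j|\ge R_D$ for $i\neq j$, and $\rho(B(X_i,2R_D)\setminus B_i)\le1$.
\end{itemize}
\end{proposition}

Let $\rho^o$ be the part of $\rho$ outside the cores, and let $\tm=\rho^odx+\sum_iM_i\delta_{X_i}$. The right side of \eqref{mom} equals
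\begin{equation}\label{point}
\int P_\ve(\rho^o)\nabla\cdot\xi+\frac12\iint_{x\ne y}(\xi(x)-\xi(y))\cdot\nabla G(x-y)\,d\tm\,d\tm+O(\ve^{\sigma/2}\|\xi\|_{C^2}).
\end{equation}
Indeed, $\xi$ is affine on $B_i$ up to the stated error. For affine $\xi$, the pressure and the self-interaction of the radial profile cancel by Lemma \ref{profile}(a). If $x\in B_i$ and $y\notin B_i$, moving $x$ to $X_i$ changes the kernel by $O(\|\xi\|_{C^1}|x-X_i|/|y-X_i|)$. This is acceptable because $\int_{B_i}\rho|x-X_i|\ls\ve L$. The same replacement can be made in \eqref{planar}.

\subsection{A friction weight of bounded variation}
Fix $\beta=\sigma/100$. We call a time \emph{good} if $t\ge\ve^2$ and $D(t)\le\ve^{-\beta}$, and \emph{bad} otherwise. The bad times have measure $O(\ve^\beta L)$. Let $b=J/\rho$ and $D_t=\partial_t+b\cdot\nabla$, so that $\int\rho|b|^2\le D$. Define
\[
m_r(x)=\int\frac{r^2\rho(y)\,dy}{r^2+|x-y|^2},\qquad
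\gamma(x)=\frac1{\beta L}\int_{\ve^{2\beta}}^{\ve^\beta}\frac{1}{\Gamma(\max\{8\pi,\,m_r(x)-1/L\})}\,\frac{dr}r .
\]
Then $1\le\gamma\ls1$. The weight is defined at all times and is Lipschitz along the flow of $b$.

We call $x$ \emph{active} if $m_{\ve^\beta}(x)\ge8\pi+1/L$. At other points $\gamma=1$ and $D_t\gamma=0$. For active $x$, let $r(x)$ be the least $r\ge\ve^{2\beta}$ with $m_r(x)\ge8\pi+1/L$, and put
\[
H(x)=\int\frac{|x-y|^2\rho(y)\,dy}{(r(x)^2+|x-y|^2)^2}.
\]
The following Hardy-type estimate is proved in Appendix C.

\begin{lemma}\label{hardy}
For all $t\ge\ve^2$ we have $\int_{\rm active}\rho H\ls1+D$. At good times, every active point lies within $C\ve^\beta$ of some $X_i$, and
\[
\int_{y\ne X_i}\frac{d\tm(y)}{\ve^{4\beta}+|y-X_i|^2}\ls\ve^{-\beta}.
\]
\end{lemma}

\begin{proposition}\label{bv}
The function $s(t)=\int\rho|D_t\gamma|$ satisfies $\int_0^Ts\ls1$. At good times, $\gamma=1/\Gamma(M_i)+O(1/L)$ on $B_i$, and $\rho^o(\{\gamma\ne1\})\ls\ve^\beta$.
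\end{proposition}
\begin{proof}
We have
\[
|D_tm_r(x)|\le\int\frac{2r^2|x-y|}{(r^2+|x-y|^2)^2}\,(|b(x)|+|b(y)|)\rho(y)\,dy .
\]
Only the scales $r\ge r(x)$ contribute to $D_t\gamma$. Integrating against $dr/r$ and applying the Cauchy--Schwarz inequality gives
\[
s\ls\frac1L\int_{\rm active}\int\frac{|x-y|\,(|b(x)|+|b(y)|)}{r(x)^2+|x-y|^2}\rho(y)\rho(x)\ls\frac{D^{1/2}}L\Big(\int_{\rm active}\rho H\Big)^{1/2}.
\]
So $s\ls(1+D)/L$ for $t\ge\ve^2$, while $s\ls\ve^{-2\beta}D^{1/2}$ for $t<\ve^2$. Now use $\int D\ls L$. At good times, Lemma \ref{hardy} gives $m_r=M_i+O(\ve^\beta)$ on $B_i$ and $\rho^o(B(X_i,C\ve^\beta))\ls\ve^\beta$. The remaining claims follow.
\end{proof}

\subsection{The momentum balance}
The friction $\rho/\eta_\ve$ in \eqref{mom} varies across a core. The next lemma replaces it by a constant, up to the time derivative of a small quantity.

\begin{lemma}\label{corr}
There is a linear functional $Q_t(\xi)$ such that $|Q_t(\xi)|\ls\ve L^C\|\xi\|_\infty$ and $|\frac d{dt}Q_t(\xi)|\ls L^CD^{1/2}\|\xi\|_{C^1}$ at all times, and at good times
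\[
\frac d{dt}Q_t(\xi)=\sum_i\int_{B_i}\Big(\frac\rho{\eta_\ve}-\frac1{\Gamma(M_i)}\Big)J\cdot\xi+O\Big(\frac{D^{1/2}}L\|\xi\|_{C^1}\Big).
\]
\end{lemma}
\begin{proof}
\emph{Step 1: correctors.} Let $R=L^K$ with $K$ large, and let $\vt_R=\vt(\cdot/R)$. For $M\in L^{-4}\mathbb Z$ with $8\pi+3/L\le M\le m+2$, put
\[
\chi_M^j(x)=\lambda\,\vt_R(y)\big(\Psi^j(y)-y_j/\Gamma(M)\big),\qquad y=x/\lambda,
\]
where $\lambda\ls\ve\sqrt L$ and $\Psi^j$ correspond to $M$. Put $\chi_M^j=0$ at the smaller points of $L^{-4}\mathbb Z$, and interpolate linearly in $M$. Then $\chi^j_M$ is supported in $|x|\le\ve L^C$, and its $k$th derivatives in $x$, $k\le2$, are $O(\ve^{1-k}L^C)$. The same holds for $\partial_M\chi^j_M$.

We claim that, at a good time and for $|M-M_i|\le L^{-4}$,
\begin{align}
\int J\cdot\nabla\chi^j_M(\cdot-X_i)&=\int_{B_i}\Big(\frac\rho{\eta_\ve}-\frac1{\Gamma(M_i)}\Big)J_j+O(D^{1/2}/L),\label{c1}\\
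\int\rho\,\nabla\chi_M^j(\cdot-X_i)&=O(1/L).\label{c2}
\end{align}
It suffices to consider $M\in L^{-4}\mathbb Z$ with $|M-M_i|\le2L^{-4}$. If $\chi_M=0$, then $a_i\ls1/L$, so both frictions are $1+O(1/L)$ and the claim holds. Otherwise $\rho/\cU_M(\cdot-X_i)=1+O(L^{-2})$ on the support of $\chi_M(\cdot-X_i)$, and we use the variable $y$. By Lemma \ref{profile}(e) and the choice of $K$, the region $|y|\ge R$ contributes only admissible errors. Then \eqref{c2} follows from $\Lambda-M/\Gamma(M)=0$. Since $J=-\eta_\ve\nabla w$, the two sides of \eqref{c1} differ, up to admissible errors, by the rescaled integral
\[
\int\vt_R\,Z^j\cdot\nabla w=-\int(w-\bar w)\,Z^j\cdot\nabla\vt_R .
\]
Here $\bar w$ is the angular mean of $w$, which may be inserted because $Z^j\cdot\nabla\vt_R$ has angular mean zero. The Poincar\'e inequality on circles bounds this term by $CR^{-c}D^{1/2}$.

\emph{Step 2: the functional.} Let $r_0=\ve^{1-\sigma/4}$. Let $\hat M(x)$ and $\hat X(x)$ be the mass and the barycentre of $\vt((\cdot-x)/r_0)\rho$. Define
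\[
Q_t(\xi)=\sum_j\int\rho(x)\,\xi_j(x)\,\chi^j_{\hat M(x)}(x-\hat X(x))\,dx .
\]
Where $\hat M\ge8\pi$ we have $r_0|D_t\hat M|+|D_t\hat X|\ls|b(x)|+D^{1/2}$. The terms in which $D_t$ falls on $\xi_j$ or on $\hat M$ are $O(\ve^cD^{1/2}\|\xi\|_{C^1})$. Up to this error,
\begin{equation}\label{dQ}
\frac d{dt}Q_t(\xi)=\sum_j\int\rho\,\xi_j\,\nabla\chi^j_{\hat M}(x-\hat X)\cdot(b-D_t\hat X).
\end{equation}
This proves the bounds valid at all times.

Now let $t$ be good. A point $x$ in the support of the integrand is active, so it is close to a core. By Proposition \ref{cores}, its averaging window lies in $B_i$ and carries mass at least $8\pi$. Hence $\hat X(x)=X_i+O(\ve L)$ and $|x-X_i|\le\ve L^C$. For all $x$ with $|x-X_i|\le\ve L^C$, Proposition \ref{cores}(a) and the decay of $U_a$ give
\[
\hat M=M_i+O(\ve^c),\quad \hat X=X_i+O(\ve^{1+c}),\quad D_t\hat X=\frac1{M_i}\int_{B_i}J+O\big(\ve^c(|b|+D^{1/2})\big).
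\]
The last formula holds because the mass in $B_i\setminus B(X_i,r_0/2)$ is $O(\ve^c)$. We may therefore freeze $\xi$, $\hat M$, $\hat X$ and $D_t\hat X$ in \eqref{dQ}. The result follows from \eqref{c1} and \eqref{c2}.
\end{proof}

For a test function $\psi$, write $H_\psi(x,y)=(\nabla\psi(x)-\nabla\psi(y))\cdot\nabla G(x-y)$ and $N_t(\psi)=\int\psi\gamma\rho+Q_t(\nabla\psi)$. At good times put
\[
\cS_t(\psi)=\int\rho^o\Delta\psi+\frac12\iint_{x\ne y}H_\psi\,d\tm\,d\tm,
\]
and at bad times put $\cS_t=0$. Note that $|\cS_t(\psi)|\ls\|\nabla^2\psi\|_\infty$.

\begin{theorem}
{\bf(Approximate momentum balance)} There is $e(t)\geq0$ with $\int_0^Te=o(1)$ such that, for a.e.\ $t$ and all smooth $\psi$,
\begin{equation}\label{L1}
\frac d{dt}N_t(\psi)=\cS_t(\psi)+\int\psi\rho\,D_t\gamma+O(e(t)\|\psi\|_{C^3}).
\end{equation}
If $t$ is bad, or if $\nabla\psi$ vanishes on the cores, then also
\begin{equation}\label{L0}
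\frac d{dt}\int\psi\rho=\cS_t(\psi)+O(e(t)\|\psi\|_{C^3}).
\end{equation}
\end{theorem}
\begin{proof}
Take $e=(1+D^{1/2})(L^{-1}+L^C1_{\rm bad})$. Then $\int_0^Te\ls L^{-1/2}+\ve^{\beta/2}L^C$, and both formulas are immediate at bad times. In general,
\[
\frac d{dt}\int\psi\gamma\rho=\int\gamma J\cdot\nabla\psi+\int\psi\rho D_t\gamma .
\]
At good times $\rho/\eta_\ve=1+O(L^{-2})$ outside the cores. By Proposition \ref{bv} and Lemma \ref{corr}, $\int\gamma J\cdot\nabla\psi+\frac d{dt}Q_t(\nabla\psi)$ equals the left side of \eqref{mom} with $\xi=\nabla\psi$, up to $O(e\|\psi\|_{C^2})$. Now apply \eqref{point}. Under the hypothesis of \eqref{L0}, $\int J\cdot\nabla\psi$ already equals that left side up to the same error.
\end{proof}

\section{Convergence analysis}
We call $x$ \emph{heavy} at time $t$ if $\rho(B(x,\ve^{\beta/2}))\ge8\pi-1/L$. Active points and centres of cores are heavy.

\subsection{A rough estimate}
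If $\psi\ge0$ and $x$ is heavy, then $\psi(x)\ls N_t(\psi)+o(1)$. Gronwall's inequality in \eqref{L1}, in either direction of time, gives
\begin{equation}\label{rough}
\int\psi\rho(t)\ls\int\psi\rho(t')+|t-t'|\,\|\nabla^2\psi\|_\infty+o(1),\qquad t,t'\in[0,T].
\end{equation}

\emph{Compactness.} Suppose that $\ve_n\to0$, $t_n-t_n'\to0$, $\rho(t_n)\rightharpoonup\mu$ and $\rho(t_n')\rightharpoonup\mu'$. By \eqref{rough}, every limit of $\rho$ at intermediate times is at most $C\mu$. Heavy points at these times therefore accumulate only at a finite set of atoms of $\mu$. By \eqref{L0}, $\int\psi\,d\mu=\int\psi\,d\mu'$ for all smooth $\psi$ that are constant near each of these atoms. Such functions are dense in $C(\T)$, so $\mu=\mu'$. The Arzel\`a--Ascoli argument gives a subsequence converging locally uniformly in time to a continuous curve $\mu_t$. The set $\Sigma$ is then closed, and heavy points accumulate only on $\Sigma$. By the last bound in Lemma \ref{apriori}, $\mu_t$ gives positive mass to every open set.

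\emph{No small atoms.} Suppose that $M_0=\mu_{t_0}(\{x_0\})\in(0,8\pi)$ with $t_0>0$. Given a small $\kappa>0$, choose $r_1$ with $\mu_{t_0}(\bar B(x_0,2r_1))\le M_0+\kappa$. Let $r\ll r_1$ and $t_0-\kappa^3r^2\le t\le t_0$. By \eqref{rough}, the mass in $\kappa r<|x-x_0|<r_1$ is $O(\kappa)$. By continuity, the mass in $B(x_0,r_1)$ is $M_0+O(\kappa)$, so there are no cores near $x_0$. For $\psi=|x-x_0|^2\vt((x-x_0)/r)$ and good $t$ we obtain
\[
\cS_t(\psi)=4M_0-\frac{M_0^2}{2\pi}+O(\kappa),
\]
which is bounded below by a positive constant $c_1$ if $\kappa$ is small. Then \eqref{L0} gives $\int\psi\,d\mu_{t_0}\ge c_1\kappa^3r^2$. This is impossible, since the left side is $o(r^2)$ as $r\to0$.

\emph{Regularity off $\Sigma$.} We use the small-mass argument of \cite{SS,LSV}. Near a point of $\{t>0\}\setminus\Sigma$, choose a cutoff $\zeta(x)$ whose support carries mass at most $\kappa$. Put $E=\int\rho^2\zeta^8$ and $F=\int\rho^3\zeta^8$. Since $0\le\eta_\ve\le\rho$, integration by parts gives
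\[
E'+2\int|\nabla\rho|^2\zeta^8\le3F+C_\zeta\Big(1+\int|\nabla\phi|^3\zeta^5\Big).
\]
The Hardy--Littlewood--Sobolev inequality gives $\int|\nabla\phi|^3\zeta^5\le C_\zeta(1+\|\rho\zeta^{5/3}\|_{6/5}^3)\le C_\zeta(1+F^{1/4})$. The embedding $W^{1,1}\subset L^2$, applied to $\rho^{3/2}\zeta^4$, gives $F\le C\kappa\int|\nabla\rho|^2\zeta^8+C_\zeta$. As $E^2\le mF$, we get $E'+cE^2\le C_\zeta$ for small $\kappa$. So $\rho$ is locally bounded in $L^\infty_tL^2_x$, and $\nabla\phi$ in $L_t^\infty L_x^p$ for all $p<\infty$. Interior parabolic regularity gives smooth bounds that are uniform in $\ve$. This proves (i), and (ii) follows by passing to the limit in \eqref{sys}.

\subsection{A refined estimate}
We shall fix small constants $0<\kappa\ll\kappa_1\ll1$, depending only on the data and $T$. Suppose that $M_0=\mu_{t_0}(\{x_0\})\ge8\pi$, $r\le1/10$, and
\begin{equation}\label{iso}
\mu_t(\bar B(x_0,4r))<M_0+\kappa,\qquad\mu_t(B(x_0,r/10))>M_0-\kappa\qquad(t_0\le t\le t_1).
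\end{equation}
By continuity, this holds for any $(t_0,x_0)\in\Sigma$ if $r$ and then $t_1-t_0$ are small.

Let $k(y)$ equal $1-|y|^2/2$ for $|y|\le1$ and $\frac12e^{2-2|y|}$ for $|y|\ge1$. This function is $C^1$, and we smooth it near $|y|=1$. The result is radially decreasing, satisfies $|\nabla^jk|\ls k$, and
\begin{equation}\label{kk}
\Delta k-4\,\frac{y\cdot\nabla k}{|y|^2}\ge\frac94k\qquad\text{for }|y|\ge\tfrac12 .
\end{equation}
Let $\ell\ll r$ and $k_\ell=k(\cdot/\ell)$. From now on, $\ve\to0$ with $\ell$ fixed, and $\ell\to0$ afterwards. We write $\cE$ for any quantity of the form $Ce^{-2r/\ell}+o(1)$. Let $\zeta$ be a cutoff equal to $1$ on $B(x_0,2r)$ and supported in $B(x_0,3r)$. Define
\[
Y(t,z)=\int\zeta\rho-N_t\big(\zeta\,(1-k_\ell(\cdot-z))\big),\qquad Y(t)=\max_{|z-x_0|\le r/2}Y(t,z),
\]
and let $z(t)$ be a maximizer. Since $\gamma\ge1$, we have $Y(t,z)\le\int\zeta k_\ell(\cdot-z)\rho+o(1)$. There are no cores near the support of $\nabla\zeta$, so \eqref{L1} and \eqref{L0} give
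\begin{equation}\label{dY}
Y'=\cS_t(\zeta k_\ell(\cdot-z))-\int\zeta(1-k_\ell(\cdot-z))\rho D_t\gamma+O(C_\ell\,e),\qquad z=z(t).
\end{equation}

We make the a-priori assumption
\begin{equation}\label{boot}
Y(t)\ge\max\{8\pi,\,M_0-\kappa_1\},
\end{equation}
which is recovered below. It implies
\begin{equation}\label{conc}
\int\zeta(1-k_\ell(\cdot-z))\gamma\rho\le M_0+\kappa-Y+o(1)\le3\kappa_1 .
\end{equation}
So the mass in $B(x_0,4r)\setminus B(z,\kappa_1^{1/4}\ell)$ is $O(\kappa_1^{1/2})$. Consequently the maximizer is interior and unique, and
\begin{equation}\label{stat}
N_t(\zeta\nabla k_\ell(\cdot-z))=0,\qquad\nabla_z^2Y(t,\cdot)\le-c\ell^{-2}\quad\text{on }B(z,\ell/4).
\end{equation}

At good times, let $M_*$ be the largest mass of a core in $B(x_0,4r)$, and let $M_*=8\pi$ if there is none. Put $I=B(z,\ell/2)$ and $\mathcal O=B(x_0,4r)\setminus I$. All these cores lie in $I$. Define
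\[
W=\int_{\mathcal O}k_\ell(\cdot-z)\,d\tm,\qquad d=\tm(I)-M_*+\tfrac{17}{16}W .
\]

\begin{lemma}\label{virial}
Under \eqref{boot}, at good times, $d\ge\max\{Y-M_*,0\}-\cE$ and $\ell^2\cS_t(\zeta k_\ell(\cdot-z))\ge d-\cE$.
\end{lemma}
\begin{proof}
Use the variable $y=(x-z)/\ell$, and let $S_2=\int_I|y|^2d\tm$. We have $Y\le\tm(I)-S_2/2+W+o(1)$, so $d\ge Y-M_*-o(1)$. We claim that
\begin{equation}\label{ctrl}
S_2+W+\Big|\int_Iy\,d\tm\Big|\ls d+\cE .
\end{equation}
If there is no core, then $d\ge Y-8\pi+S_2/2+W/16-o(1)$. Also $\gamma=1$ on the support of $\zeta$ by Lemma \ref{hardy}, so \eqref{stat} bounds the first moment by $CW+\cE$. If there is a core, then $d$ bounds both $W$ and the mass in $I$ other than the largest core. By \eqref{stat} and Proposition \ref{bv}, that core sits at $|y|\ls d+\cE$. In both cases \eqref{ctrl} follows, and so does $d\ge-\cE$.

We now split $\ell^2\cS_t$ into contributions. The cutoff $\zeta$ causes only errors $\cE$.

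\emph{Diffusion in $I$ and pairs in $I\times I$.} Apart from $G_0$, these give
\[
-2\rho^o(I)+\frac1{4\pi}\Big(\tm(I)^2-\sum_{X_i\in I}M_i^2\Big)\ge2(\tm(I)-M_*).
\]
With no core, this inequality is $(\tm(I)-8\pi)^2\ge0$. With a core, the bracket is at least $2M_*(\tm(I)-M_*)$, and $\rho^o(I)\le\tm(I)-M_*$. Since $|x\cdot\nabla G_0(x)|\ls|x|^2/\ell+e^{-1/\ell}$, the function $G_0$ contributes $O(\ell S_2+\cE)$.

\emph{Diffusion in $\mathcal O$ and pairs in $\mathcal O\times I$.} Let $F(y)=\ell\nabla G(\ell y)=-y/(2\pi|y|^2)+O(\ell)$. For $y\in\mathcal O$ and $y'\in I$,
\[
(\nabla k(y)-\nabla k(y'))\cdot F(y-y')=\nabla k(y)\cdot F(y)+y'\cdot F(y)+O(|y'|k(y)+|y'|^2).
\]
This follows from Taylor's formula if $|y'|\le1/4$, and from the boundedness of all terms otherwise. We have $\tm(I)\ge8\pi-C\kappa_1^{1/2}$, $\tm(\mathcal O)\ls\kappa_1^{1/2}$ and $\int_I|y'|\,d\tm\ls\kappa_1^{1/4}$. By \eqref{kk} and \eqref{ctrl}, these terms give at least $\frac94W-C(\kappa_1^{1/4}+\ell)(d+\cE)$.

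\emph{Other pairs.} On $\mathcal O\times\mathcal O$ the kernel is $O(k(y)+k(y'))$, which gives $O(\kappa_1^{1/2}W)$. If one point is outside $B(x_0,4r)$ and the other is in the support of $\zeta$, then $F$ and $\nabla F$ are $O(\ell/r)$. The same Taylor expansion then gives $O((\ell/r)(d+\cE))$.

The sum is at least $2d-C(\kappa_1^{1/4}+\ell/r)(d+\cE)-\cE$, which proves the lemma.
\end{proof}

Next we bound the source in \eqref{dY}. A heavy point $X$ in the support of $\zeta$ satisfies
\begin{equation}\label{src}
1-k_\ell(X-z)\ls\min\{M_0+\kappa-Y,\;Y-8\pi\}+o(1).
\end{equation}
The first bound follows from \eqref{conc}. The second is trivial if $Y\ge9\pi$. If $Y<9\pi$, the local mass is below $10\pi$, so all heavy points lie within $o(1)$ of $X$. Then $Y(t,X)\ge8\pi-o(1)$, and \eqref{stat} gives $|X-z|^2/\ell^2\ls Y-8\pi+o(1)$.

Combining \eqref{dY}, Lemma \ref{virial} and \eqref{src}, we obtain
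\begin{equation}\label{ode}
Y'\ge\ell^{-2}(d-\cE)1_{\rm good}-Cs(t)\big(\min\{M_0+\kappa-Y,Y-8\pi\}+o(1)\big)-C_\ell\,e(t).
\end{equation}
At time $t_0$ the local heavy points tend to $x_0$, and $\mu_{t_0}$ charges $B(x_0,r/2)\setminus\{x_0\}$. Hence $Y(t_0)\ge M_0+c_2e^{-r/\ell}-o(1)$, where $c_2>0$ is independent of $\ell$ and $\ve$. Gronwall's inequality and $\int s\ls1$ give
\[
M_0+\kappa-Y\ls\kappa+\ell^{-2}\cE,\qquad Y-8\pi\ge c\,c_2e^{-r/\ell}-\ell^{-2}\cE .
\]
Choose $\kappa\ll\kappa_1$, then $\ell$ small, then $\ve$ small. These bounds strictly improve \eqref{boot}, which therefore holds on all of $[t_0,t_1]$. Integrating \eqref{ode} also gives
\begin{equation}\label{spent}
\int_{t_0}^{t_1}d\;1_{\rm good}\,dt\ls\ell^2+o(1).
\end{equation}

\subsection{Recovery of the point dynamics}
\emph{The trajectory.} Letting $\ve\to0$ and then $\ell\to0$ in \eqref{boot}, we see that $\mu_t$ has an atom $x(t)\in B(x_0,r/10)$ of mass $M(t)\ge\max\{8\pi,M_0-\kappa_1\}$, for every $t\in[t_0,t_1]$. By \eqref{iso} it is the only point of $\Sigma$ in $\bar B(x_0,4r)$ at that time. Since $\Sigma$ is closed, $x(t)$ is continuous, and the local heavy points converge to it uniformly in $t$. Put
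\[
\mu_t'=\mu_t-M(t)\delta_{x(t)},\qquad\omega_\ell(t)=\ell\int\zeta|\nabla k_\ell(\cdot-x(t))|\,d\mu_t .
\]
The functions $\omega_\ell$ are continuous, uniformly bounded, and tend to $0$ pointwise as $\ell\to0$. We have $|\nabla_zY(t,x(t))|\le\omega_\ell/\ell+o(1)$, so \eqref{stat} gives
\[
|z(t)-x(t)|\ls\ell\,\omega_\ell(t)+o(1).
\]
In particular, $Y(t)\to M(t)$ in the iterated limit.

\emph{Monotonicity of the mass.} The source in \eqref{dY} is now $O(s(\omega_\ell^2+o(1)))$. Along a subsequence, $s\,dt$ converges to a finite measure on $[t_0,t_1]$. By dominated convergence, the integral of the source vanishes in the iterated limit. Lemma \ref{virial} then shows that $M$ is nondecreasing.

Suppose that $M=8\pi$ on $[t_0,t']$ with $t'>t_0$. Then $M_*\le8\pi+o(1)$ on this interval, so $d\ge Y-8\pi-\cE$. From \eqref{ode},
\[
Y(t')-8\pi\ge c\,e^{(t'-t_0)/(2\ell^2)}\big(c\,c_2e^{-r/\ell}-\ell^{-2}\cE\big).
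\]
The right side tends to infinity in the iterated limit, which is absurd. Hence $M(t)>8\pi$ for $t>t_0$.

\emph{A single core.} For each $t$ we have $M_*\le M(t)+o(1)$ and
\[
d\ge\mu'_t(B(x(t),\ell/4))+M(t)-M_*-o(1).
\]
Since $M_*$ does not depend on $\ell$, \eqref{spent} implies that $M_*\to M(t)$ in measure, and that
\begin{equation}\label{neck}
\int_{t_0}^{t_1}\mu_t'(B(x(t),\ell))\,dt\ls\ell^2\qquad\text{for small }\ell .
\end{equation}
A dyadic sum gives $\iint|y-x(t)|^{-1}d\mu_t'\,dt<\infty$, so $A$ is integrable. As $M(t)>8\pi$, the atom is the limit of a single core, and $\mu_t'$ has no other local atoms. For smooth $\psi$ supported in $B(x_0,3r)$ we therefore have, in measure in $t$,
\begin{align*}
N_t(\psi)&\to\int\psi\,d\mu_t'+\frac{M}{\Gamma(M)}\psi(x(t)),\\
\cS_t(\psi)&\to\int\Delta\psi\,d\mu_t'+\frac12\iint H_\psi\,d\mu_t'd\mu_t'+M\int H_\psi(x(t),y)\,d\mu_t'(y).
\end{align*}
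The convergence is uniform over bounded subsets of $C^3$.

\emph{The law of motion.} Let $p=-\ell^2\nabla k_\ell$. Then $p(y)=y$ for $|y|\le\ell/2$, $|p|\ls\ell$, and $|\nabla p|+\ell|\nabla^2p|\ls k_\ell$. Differentiate the identity in \eqref{stat} using \eqref{L1}:
\[
N_t(\zeta\nabla p(\cdot-z))\,\dot z=\cS_t(\zeta p(\cdot-z))+O(\ell s+C_\ell\,e).
\]
The matrix on the left has a uniformly bounded inverse. In the iterated limit it tends to $M/\Gamma(M)$ times the identity. As $\ve\to0$, the first term on the right differs from $MA$ by at most
\[
C\int k_\ell(y-x(t))\Big(\frac1\ell+\frac1{|y-x(t)|}\Big)d\mu_t'(y)+\ell^{-1}\cE .
\]
By \eqref{neck} and dominated convergence, this tends to $0$ in $L^1(dt)$ as $\ell\to0$. Hence $\dot z\to\Gamma(M)A$ in $L^1(t_0,t_1)$, while $z\to x$ uniformly. This proves \eqref{law} on $[t_0,t_1]$.

\emph{Continuation.} We have shown that each point of $\Sigma$ starts a unique local curve with nondecreasing mass. At a finite endpoint $t'$, the limit points of the curve form a connected subset of the finite set $\{x:(t',x)\in\Sigma\}$. So the curve has a limit, the mass there is at least $M(t'-)$, and the curve continues. Forward uniqueness shows that curves which meet coincide afterwards. By weak continuity, the merged atom has at least the sum of their masses. Thus the total mass carried by $\Sigma$ is nondecreasing, and it rises by at least $8\pi$ whenever an atom appears that lies on no earlier curve. This proves (iii).

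Finally, the bounded monotone function $M$ has finitely many jumps of size at least $\kappa/2$ in $[t_0,T]$. If $t'>t_0$ is any other time, then \eqref{iso} holds on a neighbourhood of $t'$, with the curve restarted slightly before $t'$. This proves (iv) and completes the proof of Theorem \ref{main}.\qed

\section{Conclusions}
For $\theta=0$, the subsequential limits of the two saturated PKS models have been described for all time. They consist of a smooth density and finitely many growing atoms, which move with the mobility $\Gamma(M)$ and merge on contact. The saturation mechanism leaves a trace in the limit through $\Gamma$, so \eqref{law} provides a benchmark for simulations that run past blow-up. We have not proved uniqueness of the limit or a rate of convergence, and the case $\theta>0$ is not treated.

\appendix
\section{Proof of Lemma \ref{profile}}
\emph{Part (c).} Uniqueness for the ODE along lines gives $U>0$ and $U=g_a(V)$, with $-\Delta V=U$. The function $U$ is Lipschitz and integrable, so it tends to $0$ at infinity. Testing $\nabla P^a(U)=U\nabla V$ with $y\vt(y/R)$ and letting $R\to\infty$ gives $8\pi\int P^a(U)=(\int U)^2$.

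We now follow Lions \cite{Li}. The function $V$ is real analytic. Let $q(\tau)$ and $\mathcal A(\tau)$ be the mass and the area of $\{V>\tau\}$. At regular values, $q=\int_{V=\tau}|\nabla V|$ and $-\mathcal A'=\int_{V=\tau}|\nabla V|^{-1}$. The Cauchy--Schwarz and isoperimetric inequalities give $-qq'\ge4\pi g_a(\tau)\mathcal A$. Integration yields $(\int U)^2\ge8\pi\int P^a(U)$, so equality holds throughout. Some superlevel set is therefore a disc, with $|\nabla V|$ constant on its boundary. Thus $V$ has the same Cauchy data on this circle as its rotations, and it is radial by analyticity. Scaling gives the stated form.

\emph{Part (a).} On the relevant range, $g_a(V)$ is comparable to $e^V$. If the mass enclosed by some circle exceeds $4\pi$, then $U_a$ decays integrably. So $M(a)<\infty$ in all cases. The identity above applies and gives $M(a)\ge8\pi$. Locally uniformly in $a$, a fixed disc therefore carries mass at least $7\pi$, and the bounds on $U_a$ follow. The radial function $v=\partial_aV_a$ satisfies $v(0)=0$ and $|\Delta v|\ls(1+|y|)^{-7/2}(1+|v|)$. Hence $|v|\ls\log(2+|y|)$. In particular $M$ is Lipschitz.

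\emph{Part (b).} We have $U_0=(1+|y|^2/8)^{-2}$, so $M(0)=8\pi$. For $a>0$ let $u(r)=aU_a(\sqrt a\,r)$ and $v=r^2u$, and let $f''=1/\eta$. As functions of the enclosed mass $q\in(0,M(a))$,
\[
\frac{dv}{dq}=\frac1\pi-\frac{\eta(u)}u\frac q{4\pi^2},\qquad\frac{d}{dq}f'(u)=-\frac q{4\pi^2v},
\]
and $v$ vanishes at both endpoints. Since $\eta(u)/u$ has a negative derivative, this system is cooperative. So for $a_1<a_2\le2a_1$ we have $v_2\ge v_1$ and $f'(u_2)-f'(u_1)\ge f'(a_2)-f'(a_1)$. For $q\le1$ we have $v_1\ge q/2\pi$, hence $u_1\ge ca_1$, hence $u_2-u_1\ge c(a_2-a_1)$. Therefore $v_2\ge c(a_2-a_1)$ at $q=M(a_1)$. As $dv/dq$ is bounded, $M(a_2)-M(a_1)\ge c(a_2-a_1)$. Finally, $f'(u(r))\ge f'(a)-ar^2/4$, which shows that $M(a)\to\infty$ as $a\to a_*$.

\emph{Part (d).} Expand $z$ in angular modes. Modes $0$ and $1$ vanish because of the conditions at the origin. The function $h=-V_a'>0$ solves the equation of mode $1$, and $h\sim M/(2\pi r)$ at infinity. Let $z_n$ be a regular solution of mode $n\ge2$ that is positive near $0$. Then
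\[
\big(rh^2(z_n/h)'\big)'=(n^2-1)z_nh/r .
\]
So $z_n$ stays positive and $rh^2(z_n/h)'$ increases. This gives first $z_n\ge cr$ and then $z_n\ge cr\log r$ for large $r$, contrary to the growth assumption.

\emph{Part (e).} Write $\eta=\eta^a(U_a)$, which is comparable to $U_a$. The supremum defining $\Lambda$ is attained when $\nabla\Psi^1$ is the projection of $(U_a/\eta)e_1$ onto gradients in $L^2(\eta\,dy)$. By symmetry $\Psi^1$ has the stated form, and $\Psi^2$ is its rotation. The Euler--Lagrange equation gives $\nabla\cdot Z^j=0$ and $\int U_a\nabla\Psi^j=\Lambda e_j$. Testing with truncated multiples of $y_1$, and completing the square, gives
\[
M^2\Big/\int\eta\le\Lambda\le\int U_a^2/\eta .
\]
So $\Lambda(0)=8\pi$, and $\Lambda>M$ for $a>0$.

On each circle, $\Psi^j/|y|$ is bounded in $L^2$ by the angular derivative of $\Psi^j$. Let $\mathcal T(R)=\int_{|y|>R}\eta|\nabla\Psi^j|^2$. Testing the equation with $(1-\vt(\cdot/R))\Psi^j$ gives $\mathcal T(2R)\ls\mathcal T(R)-\mathcal T(2R)+R^{-3/2}$. Iteration yields the power decay, and interior elliptic estimates yield the pointwise bounds. By (a), $U_{a'}/U_a=1+O(|a-a'|(1+|y|)^{c/2})$ for $a'$ near $a$, and likewise for $\eta$. Using the maximizer for $a$ as a competitor for $a'$, and conversely, shows that $\Lambda$ is Lipschitz.\qed

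\section{Proof of Proposition \ref{cores}}
In the variables of Lemma \ref{apriori}, the flux $\ve^3J$ is Lipschitz and its squared $L^2$ norm is $O(\ve^2D)=O(\ve)$. Hence $|\ve^3J|\ls\ve^{1/4}$ everywhere. For a point $X$ with $a=\ve^2\rho(X)\ge L^{-2}$, put $\lambda=\ve/\sqrt a$ and
\[
u(y)=\lambda^2\rho(X+\lambda y),\qquad v(y)=\phi(X+\lambda y)-\phi(X).
\]
Then
\begin{equation}\label{B1}
|\nabla u-\eta^a(u)\nabla v|\le\ve^{1/5},\qquad v(y)=\frac1{2\pi}\int_{|x|<1/\lambda}\log\frac{|x|}{|y-x|}\,u(x)\,dx+O(\lambda|y|).
\end{equation}
The gradient of the last error term is $O(\lambda)$.

\emph{Step 1: centres.} Consider a sequence $\ve\to0$ along which $u$ is bounded by a fixed constant on balls exhausting $\R^2$. By \eqref{B1}, a subsequence converges in $C^1_{\rm loc}$ to one of the solutions in Lemma \ref{profile}(c). We call $X$ a \emph{centre} if it is a local maximum of $\rho$, $a\ge L^{-2}$, and $u\le2$ on $B_{L^8}$. At centres, $u-U_a\to0$ locally uniformly.

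Every point with $\ve^2\rho\ge L^{-2}$ lies within $\ve L^{11}$ of a centre. To see this, repeatedly move by at most $\ve L^{10}$ to a point where $\rho$ is at least twice as large. This stops after $O(\log L)$ moves. At the final point the compactness above applies, and it provides a nearby local maximum, which is a centre.

\emph{Step 2: centres are isolated.} We claim that $\rho(B(X,r))-M(a)\to0$ along any sequence of centres and radii with $\ve\to0$, $r/\lambda\to\infty$ and $r^2(1+D)\to0$. Since the total mass is bounded, we can enlarge $r$, keeping $r^2(1+D)\to0$, so that the mass in $B(X,Kr)\setminus B(X,r/K)$ tends to $0$ for some $K\to\infty$. Pass to a subsequence along which $\rho(B(X,r))\to M_{\rm tot}$.

Choose a maximal family of sequences of points in $B(X,r)$, at mutual distances $\gg\ve$, along which $\ve^2\rho$ stays bounded below. By Step 1 each gives a limit profile of mass $M_j>8\pi$, so the family is finite. Away from these points $P_\ve/\rho\to1$. Let $M'=M_{\rm tot}-\sum M_j$. Then \eqref{planar} with $\xi=y\vt(y/r)$, together with Lemma \ref{profile}(a), gives
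\[
M_{\rm tot}^2=\sum M_j^2+8\pi M' .
\]
If the family is not empty, then $8\pi M'\ge2M_1(M_{\rm tot}-M_1)\ge16\pi M'$. So $M'=0$ and $M_{\rm tot}=M_1$. If $a$ has a positive limit, this single profile is the one at $X$. If $a\to0$, then $M'\ge8\pi$, so the family is empty and $M_{\rm tot}=8\pi$. The claim follows.

Consequently, for each $\kappa>0$ there is $K$ such that, for small $\ve$ and every centre,
\begin{equation}\label{B2}
\rho\big(\{K\lambda\le|x-X|\le K^{-1}(1+D)^{-1/2}\}\big)\le\kappa,\qquad\rho(B(X,K\lambda))\ge8\pi-\kappa .
\end{equation}
We fix a small $\kappa$ and take $c_0=1/(20K)$.

\emph{Step 3: decay.} Let $R=\ve^{-\sigma_1}$ with $\sigma_1$ small. We use \eqref{B1} and \eqref{B2} for $2K\le|y|\le R$. The region $|x|\le K$ contributes at most $C-(4-\kappa)\log|y|$ to $v(y)$, and the region $|x|\ge2|y|$ contributes at most $C$. The remaining region contributes at most $C+C\kappa\log|y|$. Here we split the logarithmic singularity at distance $1/|y|$ from $y$ and use $u\ls|y|$ there, which holds because $u\le2$ on $B_{L^8}$ and $u\ls L^2$ everywhere. Also $\log(|x|/|y-x|)\ge-\log(1+|y|/|x|)$. Thus on $B_R$
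\[
-C\log(2+|y|)\le v(y)\le C-\tfrac72\log(1+|y|).
\]
Write $u=g_a(v+h)$. Then $h(0)=0$ and $|\nabla h|\ls\ve^{1/5}/u$. As long as $|h|\le1$ along a ray, $u\ge cR^{-C}$. If $\sigma_1$ is small, it follows that on $B_R$
\[
|h|\le\ve^{1/6}\le1/R,\qquad u\ls(1+|y|)^{-7/2}.
\]

\emph{Step 4: a power rate.} Let $z=v-V_a$. Then $z(0)=0$ and $|\nabla z(0)|\ls\ve^{1/5}$. On $B_R$ we have $|u-U_a|\ls(1+|y|)^{-7/2}(|z|+|h|)$. Subtract the linear part at $0$ from the integral formulas for $v$ and $V_a$, and use
\[
\Big|\log\frac{|x|}{|y-x|}-\frac{x\cdot y}{|x|^2}\Big|\ls|y|\Big(\frac1{|x|}+\frac1{|x-y|}\Big).
\]
For $|y|\le R/2$ this gives
\begin{equation}\label{B3}
\frac{|z(y)|}{1+|y|}\ls\frac1R+\int_{B_{R/2}}\Big(\frac1{|x|}+\frac1{|x-y|}\Big)\frac{|z(x)|\,dx}{(1+|x|)^{7/2}}.
\end{equation}
Let $\mathcal N$ be the supremum of the left side over $B_{R/2}$, and suppose that $\mathcal NR\to\infty$ along a sequence. Since $-\Delta z=u-U_a+O(\lambda^2L)$, a subsequence of $z/\mathcal N$ converges in $C^1_{\rm loc}$ to a function as in Lemma \ref{profile}(d), hence to $0$. Dividing \eqref{B3} by $\mathcal N$ then gives $1\le o(1)$, a contradiction.

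So $\mathcal N\ls1/R$, and $u/U_a=1+O(R^{-1/2})$ on $B_{R^{1/3}}$. This gives (a) with $\sigma=\sigma_1/4$. Let $\{X_i\}$ be a maximal $R_D$-separated family of centres. Then (c) follows from \eqref{B2}. Also by \eqref{B2}, every centre is within $2K\ve L$ of some $X_i$, so (b) follows from Step 1.\qed

\section{Proof of Lemma \ref{hardy}}
Since $H\le m\ve^{-4\beta}$, we may assume that $D\le\ve^{-4\beta}$, so that Proposition \ref{cores} applies. We use \eqref{planar} with $\xi=y/q(y)$, where $q(y)=r^2+|y|^2$. Integrals are restricted to $B_1$, which changes $m_r$ by $O(r^2)$ and the other quantities by $O(1)$. We have $\nabla\cdot\xi=2r^2/q^2$ and
\begin{equation}\label{C1}
K_\xi(y,y')=\frac1{2q(y)q(y')}\Big(q(y)+q(y')-\frac{(|y|^2-|y'|^2)^2}{|y-y'|^2}\Big)\ge\frac{r^2-|y||y'|}{q(y)q(y')} .
\end{equation}

\emph{Points near a core.} Take $X_i$ as origin and $r=\ve^{2\beta}$. Let $I_i=\int_{y\ne0}d\tm/q$. Use the point-mass form \eqref{point} of \eqref{planar}, whose additional error is $O(\ve^{\sigma/2}r^{-3})=o(1)$. The pressure term is at most $(2+o(1))I_i$. The interaction with the core is $-M_iI_i/2\pi\le-4I_i$. By \eqref{C1} and Proposition \ref{cores}(c), the other interactions contribute at most
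\[
\frac1{4\pi}\Big(\int\frac{|y|}{q}\,d\tm\Big)^2\le\frac{I_i}{2\pi}+\frac C{R_D^2}.
\]
Hence $I_i\ls(1+D)^{1/2}(1+I_i)^{1/2}+R_D^{-2}$, and so $I_i\ls1+D$. This proves the last assertion of the lemma.

For active $x\in B_i$ we obtain $H(x)\ls1+I_i$. Now let $x\notin B_i$ be active, with $|x|\le R_D$. If $|x|\ge2\ve^{1-\sigma}$, the disc $B(x,|x|/2)$ has mass at most $1$, so $m_{r'}(x)\le1+4m(r')^2/|x|^2$ for all $r'$. In all cases, therefore, $|x|\ls r(x)\le\ve^\beta$ and $H(x)\ls1/q(x)$. The points within $R_D$ of $X_i$ thus contribute $O(1+I_i)$ to $\int\rho H$.

\emph{Other points.} Let $x$ be active and farther than $R_D$ from every $X_i$, and take $x$ as origin. We may assume that $r_0:=r(x)\le R_D$, since otherwise $H(x)\le mR_D^{-2}$. On $B(x,R_D/2)$ we have $P_\ve\le(1+C_1L^{-2})\rho$. Put
\[
n_r=m_r-8\pi(1+C_1L^{-2}),\qquad H_r=\int\frac{|y|^2\rho}{q^2},\qquad E_r=\int\frac{|y|\rho}q .
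\]
For $r\ge r_0$ we have $n_r\ge1/(2L)$. Note that $\int r^2\rho/q^2=m_r/r^2-H_r$. For $r_0\le r\le R_D$, \eqref{planar} and \eqref{C1} give
\[
\frac{m_rn_r}{4\pi r^2}+2H_r\le\frac{E_r^2}{4\pi}+\frac{CH_r^{1/2}}{R_D}+\frac C{R_D^2},
\]
and hence
\begin{equation}\label{C2}
\frac{2n_r}{r^2}\le\frac{E_r^2}{4\pi}+\frac C{R_D^2}.
\end{equation}
Since $E_r^2\le mH_r$ and $\partial_rn_r=2rH_r$, it follows that $n_r\le Cr\partial_rn_r+Cr^2/R_D^2$. Integrating from $r$ to $R_D$ gives
\begin{equation}\label{C3}
n_r\ls(r/R_D)^c .
\end{equation}
At good times $r_0/R_D\ls\ve^{\beta/2}$, so \eqref{C3} contradicts $n_{r_0}\ge1/(2L)$. This proves the second assertion.

It remains to show that $H(x)\ls R_D^{-2}$. Fix $K$ large and $\kappa$ small, and let $r=Kr_0$. We may assume that $r\le\kappa R_D$, since otherwise the bound is trivial. Put $q_0=r_0^2+|y|^2$ and $W_0=\int|y|^2\rho/(qq_0)$. Then
\[
n_r\ge m_r-m_{r_0}=(r^2-r_0^2)W_0\ge\tfrac12r^2W_0 .
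\]
By \eqref{C3}, the mass in $r_0<|y|<\kappa R_D$ is at most $5(m_{\kappa R_D}-m_{r_0})\ls\kappa^c$. The Cauchy--Schwarz inequality gives
\[
E_r^2\le2W_0\int_{|y|<\kappa R_D}\frac{q_0}q\rho+\frac{2m^2}{\kappa^2R_D^2}\le2W_0\Big(\frac{2m}{K^2}+C\kappa^c\Big)+\frac{2m^2}{\kappa^2R_D^2}.
\]
Choose $K$ and $\kappa$ so that the bracket is at most $1$. Then \eqref{C2} gives $W_0\ls R_D^{-2}$, and $H(x)\le K^2W_0+C\ls1+D$.\qed

\end{document}
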